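\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Hm}{\mathcal{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\title[The inverse Robin problem in $C^1$ domains]{Boundary unique continuation and the inverse Robin problem with a single measurement in $C^1$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a nontrivial harmonic function which satisfies a Neumann or Robin condition on an open part of the boundary of a $C^1$ domain in $\R^n$ cannot vanish on a subset of positive surface measure of this part. Lipschitz domains with small constant and scaling critical Robin coefficients are allowed. For $n\geq3$, earlier results required a $C^{1,1}$ or convex boundary. It follows that one measurement determines the Robin coefficient. We also obtain the sharp upper bound $C\sqrt\lambda$ for the nodal volume of Neumann eigenfunctions in $C^1$ domains. The main step is a boundary three balls inequality with an almost optimal exponent.
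\end{abstract}

\maketitle

\section{Introduction}

In this article we prove that one boundary measurement determines a Robin coefficient in a $C^1$ domain of any dimension, and we settle the boundary unique continuation problem on which this depends. Let $\Omega\subset\R^n$, $n\geq2$, be a bounded connected Lipschitz domain, and let $\Gamma,\Sigma\subset\p\Omega$ be nonempty and relatively open. Consider a solution $u\in H^1(\Omega)$ of
\begin{equation}\label{eq:robin}
\begin{split}
\Delta u&=Vu\quad\text{in }\Omega,\\
\p_\nu u+\eta u&=0\quad\text{on }\Gamma,
\end{split}
\end{equation}
where $V\in L^\infty(\Omega)$ is known. The inverse Robin problem, a model for the detection of corrosion on an inaccessible surface, is to find $\eta$ from the Cauchy data $(u,\p_\nu u)|_\Sigma$ of one solution. Functions may be complex valued, and we assume that
\begin{equation}\label{eq:eta}
\eta\in L^p_{\rm loc}(\Gamma),\qquad p=n-1\ \text{ if }n\geq3,\qquad 1<p<\infty\ \text{ if }n=2.
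\end{equation}
The Cauchy data determine $u$, and hence $\eta=-\p_\nu u/u$ wherever $u\neq0$. This suffices for continuous coefficients \cite{CJ99}. For measurable ones it must be shown that $u$ cannot vanish on a subset of $\Gamma$ of positive measure. When $n\geq3$ the boundary condition is essential here, since a harmonic function in a half space can vanish together with its gradient on a boundary set of positive measure \cite{BW90}.

The corresponding question for the Dirichlet condition, in which the roles of $u$ and $\p_\nu u$ are exchanged, goes back to Lin \cite{Lin91}. It was answered for $C^{1,1}$ domains in \cite{Lin91}, for convex domains in \cite{AEK95}, for Dini domains in \cite{AE97,KN98}, and by Tolsa \cite{Tol23} for $C^1$ domains and Lipschitz domains with small constant. Less is known for the other boundary conditions. The Neumann problem was treated in $C^{1,1}$ domains by Adolfsson and Escauriaza \cite{AE97}, and in convex domains by Tao and Zhang \cite{TZ05}. Bounded Robin coefficients on a flat boundary correspond to the case $s=1/2$ of \cite[Theorem 3]{GRSU20}; see \cite{Pra26} for the fractional equation with critical potentials. Li \cite{Li25} considered $\eta\in L^p$, $p>n-1$, in $C^{1,1}$ domains. Rougher boundaries have been reached in the plane, where conjugate functions are available \cite{BBL16,CZZ25}. To our knowledge, for $n\geq3$ the problem has been open in $C^{1,\alpha}$ domains for every $\alpha<1$, even when $V=0$ and $\eta=0$.

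We say that $\p\Omega$ is \emph{$\ell$-Lipschitz at a point} if, near this point and in suitable orthonormal coordinates, $\Omega$ is the region above a graph with Lipschitz constant at most $\ell$. For every $\ell>0$, this holds at all points of a $C^1$ boundary, and at almost all points of a convex or piecewise $C^1$ boundary. In the three theorems below, $\ell_0>0$ is a constant depending only on $n$.

\begin{thm}\label{thm:inverse}
Assume that $\p\Omega$ is $\ell_0$-Lipschitz at almost every point of $\Gamma$. For $j=1,2$, let $\eta_j$ satisfy \eqref{eq:eta} and let $u_j\in H^1(\Omega)$ solve \eqref{eq:robin} with $\eta=\eta_j$. If $u_1$ and $u_2$ have the same Cauchy data on $\Sigma$, and these data are not identically zero, then $\eta_1=\eta_2$ almost everywhere on $\Gamma$.
\end{thm}

We follow the scheme which Ghosh, R\"uland, Salo and Uhlmann \cite{GRSU20} introduced for the fractional Calder\'on problem. One measurement gives the solution, and the coefficient is found by division. The division is justified by a Carleman estimate, a doubling bound, and a blow-up at a density point of the zero set. In our setting this last part takes the following form, which is the main result of the paper.

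\begin{thm}\label{thm:ucp}
Assume that $\p\Omega$ is $\ell_0$-Lipschitz at almost every point of $\Gamma$. Let $\eta$ satisfy \eqref{eq:eta} and let $u\in H^1(\Omega)$ solve \eqref{eq:robin}.
\begin{itemize}
\item[(i)] If $u$ vanishes on a subset of $\Gamma$ of positive surface measure, then $u\equiv0$.
\item[(ii)] If $V=0$, $\eta=0$, and the tangential gradient of $u$ vanishes on a subset of $\Gamma$ of positive surface measure, then $u$ is constant.
\end{itemize}
\end{thm}

The estimates behind Theorem \ref{thm:ucp} also give the upper bound in Yau's conjecture for Neumann eigenfunctions.

\begin{thm}\label{thm:nodal}
Assume that $\p\Omega$ is $\ell_0$-Lipschitz at every point. There is $C=C(\Omega)$ such that every real eigenfunction $u$ of the Neumann Laplacian in $\Omega$ with eigenvalue $\lambda>0$ satisfies
\[
\Hm^{n-1}(\{x\in\Omega:u(x)=0\})\leq C\sqrt\lambda.
\]
\end{thm}

The radial eigenfunctions of a ball show that the exponent is optimal. This bound was proved for analytic boundaries in \cite{DF90}, for $C^{1,1}$ boundaries in \cite{Faz24}, and for planar $C^{1,\alpha}$ domains in \cite{CZZ25}. The Dirichlet counterpart of Theorem \ref{thm:nodal} is due to Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN21}. We do not treat arbitrary Lipschitz domains, and we do not claim that the order of vanishing is finite at every boundary point.

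The arguments of \cite{Tol23,LMNN21} start from the almost monotonicity of a doubling index. For Dirichlet data this comes from a Rellich identity, whose boundary term has a good sign in starshaped domains. That sign is lost for Neumann data. Reflection across a $C^{1,\alpha}$ boundary does not help either, because it produces H\"older coefficients, for which unique continuation may fail \cite{Pli63}. We obtain almost monotonicity without integrating by parts on the boundary. We use a Carleman weight $e^{\tau\phi}$ which increases into the domain, as in the estimates of \cite{LR97} for smooth boundaries, and proceed as follows:
\begin{enumerate}
\item We cut off $u$ at distance $1/\tau$ from the boundary and apply an interior Carleman estimate. This creates a large error term in the boundary layer.
\item The antisymmetric part of the conjugated operator shows that the mass of $e^{\tau\phi}u$ within distance $R/\tau$ of the boundary grows at most polynomially in $R$, up to harmless errors.
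\item At scale $1/\tau$ the solution is close to an even harmonic function, and a Liouville theorem forces this mass to grow faster. Hence the error in (1) can be absorbed.
\end{enumerate}
The combination of the antisymmetric part with a radial Poincar\'e inequality in (2) is adapted from \cite[Appendix A]{GRSU20}. The subdivision arguments which follow the monotonicity result are those of \cite{Log18,Tol23,LMNN21}, and we give them in full.

Section \ref{sec:aux} sets up the local problem. Section \ref{sec:three} contains the three balls inequality and the almost monotonicity. Theorems \ref{thm:inverse}, \ref{thm:ucp} and \ref{thm:nodal} are proved in Sections \ref{sec:recov}, \ref{sec:ucp} and \ref{sec:nodal}, respectively. The interior Carleman estimate is derived in Appendix \ref{sec:carl}.

\section{Auxiliary Results}\label{sec:aux}

\subsection{Notation and local solutions}

We write $x=(x',x_n)$, $B_r=B_r(0)$, $B_r^+=B_r\cap\{x_n>0\}$, and $B'_r$ for balls in $\R^{n-1}$. The norm of $L^2(F)$ is denoted by $\|\cdot\|_F$. Equation \eqref{eq:robin} means that
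\begin{equation}\label{eq:weak}
\int_\Omega(\nabla u\cdot\nabla\varphi+Vu\varphi)\,dx+\int_\Gamma\eta u\varphi\,dS=0
\end{equation}
for all $\varphi\in C_c^\infty(\R^n)$ with $\supp\varphi\cap\p\Omega\subset\Gamma$. Normal derivatives on $\Sigma$ are defined by the same duality. We use the classical fact that a solution of $\Delta u=Vu$, $V\in L^\infty$, in a connected open set is zero if it vanishes on a nonempty open subset.

Let $\gamma:\R^{n-1}\to\R$ satisfy $\Lip\gamma\leq\ell$, where always $\ell\leq1/10$. We set
\[
d(x)=x_n-\gamma(x'),\qquad D=\{d>0\},\qquad D_r(x)=D\cap B_r(x),\qquad D_r=D_r(0).
\]
For $t>0$, mollifying the indicator function of $\{d>3t/2\}$ gives a smooth function $\chi_t$ with
\begin{equation}\label{eq:chi}
\chi_t=0\text{ on }\{d\leq t\},\qquad\chi_t=1\text{ on }\{d\geq2t\},\qquad|\nabla^j\chi_t|\leq Ct^{-j}\quad(j=0,1,2).
\end{equation}

Let $B$ be a ball of radius $R$. We call $u\in H^1(D\cap B)$ an \emph{$\ell$-solution in $B$} if $\Lip\gamma\leq\ell$ and there are functions $V,\eta$ such that, for all $\varphi\in C_c^\infty(B)$,
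\begin{gather}
R^2\|V\|_{L^\infty}\leq\ell,\qquad\int_{\p D}|\eta||\varphi|^2\,dS\leq\ell\int_D|\nabla\varphi|^2\,dx,\label{eq:small}\\
\int_D(\nabla u\cdot\nabla\varphi+Vu\varphi)\,dx+\int_{\p D}\eta u\varphi\,dS=0.\label{eq:local}
\end{gather}
By density, both relations extend to all $\varphi\in H^1(D)$ vanishing outside a compact subset of $B$. If $V=0$ and $\eta=0$, we speak of a \emph{Neumann $\ell$-solution}. Both notions are preserved by translations, by dilations, and by passing to a smaller ball. Constants in the local estimates never depend on $u,\gamma,V$ or $\eta$.

\begin{lem}[Localization]\label{lem:loc}
Let $u$ solve \eqref{eq:robin}, assume \eqref{eq:eta}, and let $\p\Omega$ be $\ell$-Lipschitz at $x\in\Gamma$. Then, in suitable coordinates, $u$ is an $\ell$-solution in $B_R(x)$ for all small $R$.
\end{lem}

\begin{proof}
For $\varphi\in C_c^\infty(B_R(x))$, H\"older's inequality and the trace Sobolev inequality give
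\[
\int_{\p D}|\eta||\varphi|^2\,dS\leq CR^{1-\frac{n-1}p}\|\eta\|_{L^p(\Gamma\cap B_R(x))}\|\nabla\varphi\|_D^2.
\]
The factor on the right tends to zero with $R$, as does $R^2\|V\|_{L^\infty}$.
\end{proof}

\subsection{Energy estimates and compactness}

\begin{lem}[Caccioppoli]\label{lem:cacc}
If $u$ is an $\ell$-solution in $B_R(x)$ and $r<R$, then
\[
\|\nabla u\|_{D_r(x)}\leq C(R-r)^{-1}\|u\|_{D_R(x)}.
\]
\end{lem}

\begin{proof}
Let $\psi\in C_c^\infty(B_R(x))$ be a real cutoff function. Testing with $\psi^2\bar u$, taking real parts and using \eqref{eq:small}, we find
$(1-\ell)\|\nabla(\psi u)\|_D^2\leq\int_D(|\nabla\psi|^2+R^{-2}\psi^2)|u|^2\,dx$.
\end{proof}

\begin{lem}[Compactness]\label{lem:comp}
Let $u_j$ be $\ell_j$-solutions in $B_R$ for graph domains $D^j$ with $0\in\p D^j$. Assume that $\ell_j\to0$ and that $\|u_j\|_{D^j_R}$ is bounded. Put $\tilde u_j(x)=u_j(x',x_n+\gamma_j(x'))$. There is a harmonic function $u_0$ in $B_R$, even in $x_n$, such that along a subsequence and for all $r<R$,
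\[
\tilde u_j\to u_0\ \text{ in }L^2(B_r^+)\text{ and in }L^2(B'_r),\qquad\int_{D^j_r}g|u_j|^2\,dx\to\int_{B_r^+}g|u_0|^2\,dx\quad(g\in C(\R^n)).
\]
\end{lem}

\begin{proof}
The maps $\Phi_j(x)=(x',x_n+\gamma_j(x'))$ preserve measure. They converge to the identity locally uniformly, and their differentials converge in $L^\infty$. By Lemma \ref{lem:cacc}, $\tilde u_j$ is bounded in $H^1(B_r^+)$ for each $r<R$ and large $j$. Compactness of the embedding and of the trace gives a limit $u_0$ and the stated convergences.

For $\varphi\in C_c^\infty(B_R)$, insert $\varphi_j=\varphi\circ\Phi_j^{-1}$ in \eqref{eq:local}. Let $\psi\in C_c^\infty(B_R)$ equal one near $\supp\varphi$. By \eqref{eq:small}, the boundary term is at most $\ell_j\|\nabla(\psi u_j)\|_{D^j}\|\nabla\varphi_j\|_{D^j}$, which tends to zero. The potential term tends to zero as well. Hence $\int_{B_R^+}\nabla u_0\cdot\nabla\varphi\,dx=0$, so the even extension of $u_0$ is harmonic.
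\end{proof}

We will twice use the following elementary fact. If $a,b>0$, $0\leq X,Y\leq Z$, and $X\leq C(e^{a\tau}Y+e^{-b\tau}Z)$ for all $\tau\geq\tau_0$, then
\begin{equation}\label{eq:opt}
X\leq C'Y^{\frac b{a+b}}Z^{\frac a{a+b}},\qquad C'=C'(C,a,b,\tau_0).
\end{equation}
Indeed, one chooses $e^{(a+b)\tau}=Z/Y$ if this value of $\tau$ is allowed, and uses $X\leq Z$ otherwise.

\section{Three Balls Inequalities at the Boundary}\label{sec:three}

\subsection{Growth away from the boundary}

We begin with the Liouville theorem and its consequence for $\ell$-solutions.

\begin{lem}[Liouville]\label{lem:liou}
Let $\zeta'\in\R^{n-1}$ and $\kappa>0$. If $u$ is harmonic in $\R^n$ and
\[
\int_{\R^n}(1+|x|)^{-n-3}e^{2\zeta'\cdot x'+2\kappa|x_n|}|u|^2\,dx<\infty,
\]
then $u\equiv0$.
\end{lem}

\begin{proof}
The function $v=e^{\zeta'\cdot x'}u$ is a tempered distribution, and $(|\xi|^2-|\zeta'|^2+2i\zeta'\cdot\xi')\hat v=0$. Thus $\hat v$ is supported in $\{|\xi|=|\zeta'|\}$. For $\psi\in C_c^\infty(\R^{n-1})$ let $g(x_n)=\int v(x',x_n)\psi(x')\,dx'$. Then $\hat g$ is supported in $[-|\zeta'|,|\zeta'|]$. On the other hand $e^{\kappa|x_n|/2}g\in L^2(\R)$, so $\hat g$ is real analytic. Hence $g=0$ for every $\psi$.
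\end{proof}

\begin{lem}[Growth]\label{lem:growth}
For $\kappa,\delta>0$ there are $K\geq5$ and $\ell>0$ with the following property. If $0\in\p D$, if $u$ is an $\ell$-solution in $B_K$, and if $\zeta\in\R^n$ satisfies $\zeta_n\geq\kappa$ and $|\zeta|\leq1/\kappa$, then
\[
\int_{D_4}e^{2\zeta\cdot x}|u|^2\,dx\leq\delta\int_{D_K}(1+|x|)^{-n-3}e^{2\zeta\cdot x}|u|^2\,dx.
\]
\end{lem}

\begin{proof}
Otherwise there are counterexamples $u_j,\zeta^j$ with $K=j$ and $\ell=1/j$. Normalize them so that the integral on the left is one. The integral on the right is then less than $1/\delta$. We may assume $\zeta^j\to\zeta$. Lemma \ref{lem:comp} and a diagonal argument give an entire harmonic function $u_0$, even in $x_n$, with
\[
\int_{B_4^+}e^{2\zeta\cdot x}|u_0|^2\,dx=1,\qquad\int_{\R^n_+}(1+|x|)^{-n-3}e^{2\zeta\cdot x}|u_0|^2\,dx\leq\frac1\delta.
\]
Since $u_0$ is even and $\zeta_n\geq\kappa$, this contradicts Lemma \ref{lem:liou}.
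\end{proof}

\subsection{The three balls inequality}

The balls in the next result are centered slightly inside the domain, as in \cite{Tol23,LMNN21}. The exponent can be taken arbitrarily close to the one for harmonic functions in $\R^n$.

\begin{prop}[Three balls]\label{prop:three}
Let $0<h\leq1/100$, $x_0=he_n$, $0<\rho_1<\rho_2<\rho_3\leq2-h$, and
\[
0<\alpha<\frac{\log(\rho_3/\rho_2)}{\log(\rho_3/\rho_1)}.
\]
There are $\ell,C>0$, depending only on these numbers and on $n$, such that if $0\in\p D$, every $\ell$-solution in $B_2$ satisfies
\[
\|u\|_{D_{\rho_2}(x_0)}\leq C\|u\|_{D_{\rho_1}(x_0)}^\alpha\|u\|_{D_{\rho_3}(x_0)}^{1-\alpha}.
\]
\end{prop}

\begin{proof}
Let $\rho=|x-x_0|$ and $\phi=\phi(\rho)=-\log\rho+\frac\mu2(\log\rho)^2$. Fix $\mu\in(0,1)$ and $\sigma>0$ so small that $\mu|\log\rho|\leq1/2$ for $\rho_1/2\leq\rho\leq2$, that $4\sigma<\min\{\rho_1,\rho_3-\rho_2\}$, and that
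\[
a=\phi(\rho_1-2\sigma)-\phi(\rho_2)+\sigma,\qquad b=\phi(\rho_2)-\phi(\rho_3-2\sigma)-\sigma
\]
are positive with $b/(a+b)>\alpha$. In this range of $\rho$ we have $1/2\leq-\rho\phi'(\rho)\leq3/2$. Assume $\ell\leq h/16$, and put
\begin{gather*}
G=D\cap\{\rho_1<\rho<\rho_3-2\sigma\},\qquad G^*=D\cap\{\rho_1-2\sigma<\rho<\rho_3\},\\
w=e^{\tau\phi}u,\qquad m=\|w\|_{G\cap\{d<3/\tau\}},\qquad E=\|w\|_{G^*\setminus G}.
\end{gather*}
We will show that $m\leq E$ for large $\tau$. In Steps 1--3, the constants $C,C_1$ depend only on $n$ and the parameters fixed so far.

\medskip
\emph{Step 1: The interior estimate.}
Let $\psi=\psi(\rho)$ be smooth, supported in $[\rho_1-\sigma,\rho_3-\sigma]$, and equal to one on $[\rho_1-\sigma/2,\rho_3-3\sigma/2]$. With $\chi=\chi_{1/\tau}$ from \eqref{eq:chi}, the function $U=\psi\chi u$ is in $H^2$ and has compact support in $G^*$. We have
\[
|(\Delta-V)U|=|2\nabla(\psi\chi)\cdot\nabla u+u\Delta(\psi\chi)|\leq C(\tau|\nabla u|+\tau^2|u|),
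\]
and the left side is supported in
\[
\big(\supp\psi\cap\{1/\tau\leq d\leq2/\tau\}\big)\cup\big(\supp\nabla\psi\cap\{d\geq1/\tau\}\big).
\]
Cover this set by balls of radius $1/(4\tau)$, centered in it, whose doubles have bounded overlap. For large $\tau$ each doubled ball lies in $G^*\cap\{d<3/\tau\}$ or in $G^*\setminus G$, and $e^{\tau\phi}$ varies on it by a bounded factor. Lemma \ref{lem:cacc} therefore gives $\|e^{\tau\phi}(\Delta-V)U\|_{\R^n}\leq C\tau^2(m+E)$. By Proposition \ref{prop:carl},
\begin{equation}\label{eq:step1}
\tau^{3/2}\|e^{\tau\phi}U\|_{\R^n}+\tau\|\p_\rho(e^{\tau\phi}U)\|_{\R^n}\leq C\tau^2(m+E).
\end{equation}

\medskip
\emph{Step 2: Polynomial growth in the boundary layer.}
Let $\rho(x)\leq2$ and $d(x)\leq h/4$. For $y=x+s(x-x_0)$ with $s\geq0$, we use $|\gamma(x')|\leq2\ell$ to get
\[
d(y)-d(x)\leq s(x_n-h)+2\ell s\leq s\big(d(x)-h+4\ell\big)\leq-\frac{sh}2\leq-\frac h4|y-x|.
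\]
Consequently, for $t\leq h/4$, each ray from $x_0$ meets $\{0<d<t,\ \rho<2\}$ in an interval of length at most $4t/h$, and $U$ vanishes near the outer endpoint. We apply the Poincar\'e inequality on these intervals. Since the polar Jacobian $\rho^{n-1}$ is increasing, this gives
\[
\|e^{\tau\phi}U\|_{\{d<t\}}\leq\frac{4t}h\|\p_\rho(e^{\tau\phi}U)\|_{\R^n}.
\]
Now $U=u$ on $G\cap\{d\geq3/\tau\}$. Together with \eqref{eq:step1} we obtain
\begin{equation}\label{eq:step2}
\|w\|_{G^*\cap\{d<R/\tau\}}\leq CR(m+E)\qquad\text{for }1\leq R\leq\tau h/4.
\end{equation}

\medskip
\emph{Step 3: Absorbing the boundary layer.}
Let $\delta>0$, to be chosen below. Take $K$ and $\ell$ from Lemma \ref{lem:growth} with $\kappa=h/16$. From now on $\tau$ is large, also in terms of $K$.

Let $y\in\p D$ have distance less than $4/\tau$ from $G$. Then $D_{K/\tau}(y)\subset G^*$. Moreover $|y_n|\leq2\ell$ and $h/2\leq\rho(y)\leq2$, so $\zeta=\nabla\phi(y)$ satisfies
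\[
\zeta_n=|\phi'(\rho(y))|\frac{h-y_n}{\rho(y)}\geq\frac h{16},\qquad|\zeta|\leq\frac3h.
\]
For $|z|\leq K$ we have $|\tau\phi(y+z/\tau)-\tau\phi(y)-\zeta\cdot z|\leq CK^2/\tau\leq1$. Lemma \ref{lem:growth}, applied to $z\mapsto u(y+z/\tau)$, thus yields
\begin{equation}\label{eq:ball}
\int_{D_{4/\tau}(y)}|w|^2\,dx\leq e^4\delta\int_{D_{K/\tau}(y)}(1+\tau|x-y|)^{-n-3}|w|^2\,dx.
\end{equation}
We integrate \eqref{eq:ball} in $y'$, over all such points $y=(y',\gamma(y'))$. If $x\in G$ and $d(x)<3/\tau$, then $x\in D_{4/\tau}(y)$ whenever $|y'-x'|<1/(2\tau)$. So the integral of the left side is at least $C^{-1}\tau^{1-n}m^2$. On the right we use $|x'-y'|+d(x)\leq3|x-y|$, which implies
\[
\int_{\R^{n-1}}(1+\tau|x-y|)^{-n-3}\,dy'\leq C\tau^{1-n}(1+\tau d(x))^{-4}.
\]
By a dyadic decomposition and \eqref{eq:step2},
\[
m^2\leq C\delta\int_{G^*\cap\{d<2K/\tau\}}\frac{|w|^2}{(1+\tau d)^4}\,dx
\leq C\delta\sum_{1\leq2^j\leq4K}2^{-4j}2^{2j}(m+E)^2\leq C_1\delta(m+E)^2.
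\]
The constant $C_1$ does not depend on $\delta$, $K$, $\ell$ or $\tau$. We choose $\delta=1/(4C_1)$, which fixes $K$ and $\ell$, and conclude that $m\leq E$.

\medskip
\emph{Step 4: Conclusion.}
By \eqref{eq:step1} we now have $\|w\|_G\leq m+\|e^{\tau\phi}U\|_{\R^n}\leq C\tau^{1/2}E$ for all $\tau\geq\tau_0$. Since $\phi$ is decreasing and $\tau^{1/2}\leq Ce^{\sigma\tau}$, it follows that
\[
\|u\|_{D_{\rho_2}(x_0)}\leq C\big(e^{a\tau}\|u\|_{D_{\rho_1}(x_0)}+e^{-b\tau}\|u\|_{D_{\rho_3}(x_0)}\big).
\]
The claim follows from \eqref{eq:opt}, because $b/(a+b)>\alpha$.
\end{proof}

\subsection{Almost monotonicity of the doubling index}

Whenever a doubling index appears, we assume that $u$ does not vanish on any nonempty open set. For $x\in\p D$ define
\[
H(x,r)=\|u\|_{D_r(x)},\qquad N(x,r)=\log\frac{H(x,2r)}{H(x,r)}.
\]

\begin{prop}[Almost monotonicity]\label{prop:mono}
For every $\epsilon>0$ there is $\ell=\ell(n,\epsilon)>0$ such that every $\ell$-solution in $B_{2r}(x)$, $x\in\p D$, satisfies
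\[
N(x,r/2)\leq(1+\epsilon)N(x,r).
\]
\end{prop}

\begin{proof}
We may assume $x=0$ and $r=1$. Apply Proposition \ref{prop:three} with $\rho_1=1/2-h$, $\rho_2=1+h$ and $\rho_3=2-h$. If $h$ is small, we can choose $\alpha$ with $(1-\alpha)/\alpha\leq1+\epsilon/2$. Then $H(0,1)\leq CH(0,1/2)^\alpha H(0,2)^{1-\alpha}$, and so
\[
N(0,1/2)\leq(1+\epsilon/2)N(0,1)+C_\epsilon.
\]
This proves the claim when $N(0,1)\geq2C_\epsilon/\epsilon$.

Suppose that the claim fails in the remaining range for $\ell_j$-solutions $u_j$ with $\ell_j\to0$. Write $H_j,N_j$ for the associated quantities at the origin, and normalize $H_j(1)=1$. Then $H_j(2)$ is bounded, and Lemma \ref{lem:comp} gives a nonzero even harmonic limit $u_0$. Expanding in spherical harmonics, we have
\[
H_0(r)^2:=\|u_0\|_{B_r^+}^2=\sum_{i\geq0}a_ir^{2i+n},\qquad a_i\geq0.
\]
Hence the doubling index of $u_0$ satisfies $0<N_0(1/2)\leq N_0(1)$. Also $N_j(1/2)\to N_0(1/2)$ and $N_0(1)\leq\liminf N_j(1)$. Passing to the limit in $N_j(1/2)>(1+\epsilon)N_j(1)$ gives $N_0(1/2)\geq(1+\epsilon)N_0(1/2)$, a contradiction.
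\end{proof}

For later use we record the case $h=1/100$, $\rho_1=h/2$, $\rho_2=1+h$, $\rho_3=2-h$ of Proposition \ref{prop:three}. If $\ell$ is small in terms of $n$, then every $\ell$-solution in $B_{2r}(x)$, $x\in\p D$, satisfies
\begin{equation}\label{eq:inside}
H(x,r)\leq C\|u\|_{B_{r/200}(x+re_n/100)}^\alpha H(x,2r)^{1-\alpha},
\end{equation}
where $C$ and $\alpha\in(0,1)$ depend only on $n$.

\section{Recovery of $\eta$}\label{sec:recov}

Here we deduce Theorem \ref{thm:inverse} from Theorem \ref{thm:ucp}, whose proof is given in the next section.

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
\emph{Step 1: The solutions agree.}
Let $B$ be a small ball centered on $\Sigma$. Extend $v=u_1-u_2$ and $V$ by zero to $B\setminus\Omega$. Since $v$ has zero Cauchy data on $\Sigma$, the extension is in $H^1(B)$ and solves $\Delta v=Vv$ in $B$. It vanishes on an open subset of $B$, hence in $B$, and therefore in $\Omega$. Thus $u_1=u_2=:u$, and $u\not\equiv0$ by the assumption on the data.

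\medskip
\emph{Step 2: Division by the solution.}
Subtracting the identities \eqref{eq:weak} for $\eta_1$ and $\eta_2$ shows that $(\eta_1-\eta_2)u=0$ almost everywhere on $\Gamma$. By Theorem \ref{thm:ucp}(i), $u\neq0$ almost everywhere on $\Gamma$. Hence $\eta_1=\eta_2$.
\end{proof}

\section{Unique Continuation from Measurable Sets}\label{sec:ucp}

Proposition \ref{prop:mono} allows the doubling index to grow slowly as $r\to0$. We will show that, at almost every point, it nevertheless stays bounded along a sequence of scales. This is enough for the blow-up argument.

For a closed cube $Q\subset\R^{n-1}$ of side $r_Q$, let
\[
\hat Q=\{(x',\gamma(x')):x'\in Q\},\qquad T(Q)=\{x:x'\in Q,\ 0<d(x)<r_Q\}.
\]
Let $\Q_k(Q)$ be the family of its dyadic subcubes of side $2^{-k}r_Q$. If $u$ is an $\ell$-solution in $B$, we call $Q$ \emph{admissible} when $B_{4r_Q}(x)\subset B$ for all $x\in\hat Q$. Subcubes of admissible cubes are admissible, and for such cubes we set
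\[
N(Q)=\max_{x\in\hat Q}N(x,r_Q).
\]

\subsection{Auxiliary results}

The first lemma is a standard stability estimate for the Cauchy problem. What matters is that the exponent does not depend on the thickness of the layer.

\begin{lem}[Smallness from a layer]\label{lem:layer}
There is $\beta=\beta(n)\in(0,1)$ with the following property. Let $0\in\p D$, $0<t<1$ and $S_t=\{|x'|<1/2,\ 0<d<t\}$. Every $\ell$-solution in $B_2$ satisfies
\[
H(0,1/16)\leq C(n,t)\|u\|_{S_t}^\beta H(0,2)^{1-\beta}.
\]
\end{lem}

\begin{proof}
Let $\rho=|x+e_n/4|$, and let $\phi$ be the weight in Proposition \ref{prop:carl} for the annulus $\{1/8<\rho<1/2\}$ and $\mu=1/8$. Note that $\rho>1/8$ on $\overline D$. Let $\psi(\rho)$ be smooth, equal to one for $\rho\leq3/8$ and to zero for $\rho\geq7/16$. We apply Proposition \ref{prop:carl} to $U=\psi\chi_{t/4}u$, and estimate the gradient terms by Lemma \ref{lem:cacc} on balls of radius $t/16$. This gives
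\[
\|e^{\tau\phi}U\|_{\R^n}\leq C(n,t)\big(e^{\tau\phi(1/8)}\|u\|_{S_t}+e^{\tau\phi(3/8)}H(0,2)\big).
\]
On $D_{1/16}\setminus S_t$ we have $U=u$ and $\rho\leq5/16$. So \eqref{eq:opt} applies with $a=\phi(1/8)-\phi(5/16)$ and $b=\phi(5/16)-\phi(3/8)$.
\end{proof}

Next comes a version of the hyperplane lemma of \cite{Log18,LMNN21}.

\begin{lem}[Drop of the index]\label{lem:drop}
There are $k_1\in\mathbb N$, $N_1\geq1$ and $\ell>0$, depending only on $n$, such that the following holds for $\ell$-solutions. If $Q$ is admissible and $N(Q)>N_1$, then some $q\in\Q_{k_1}(Q)$ satisfies $N(q)\leq N(Q)/4$.
\end{lem}

\begin{proof}
We may assume that $Q=[-\frac12,\frac12]^{n-1}$, $0\in\p D$ and $H(0,2)=1$. Write $N=N(Q)$. Fix integers $k_0,k$ with $2^{k_0}\geq1+4\sqrt n$ and $\beta(k-k_0)\geq88$. Take $\ell$ so small that Proposition \ref{prop:mono} holds with $(1+\epsilon)^k\leq2$.

Suppose that $N(q)>N/4$ for all $q\in\Q_k(Q)$. For each $q$ meeting $B'_{1/2}$, choose $x_q\in\hat q$ with $N(x_q,2^{-k})>N/4$. Then $|x_q|\leq1$, and almost monotonicity gives $N(x_q,2^{-i})\geq N/8$ for $0\leq i\leq k$. Summing over $1\leq i\leq k-k_0$, we get
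\begin{equation}\label{eq:omega}
\|u\|_{G_q}\leq\omega H(x_q,1)\leq\omega\|u\|_{D_2},\qquad G_q=D_{2^{k_0-k}}(x_q),\qquad\omega=e^{-(k-k_0)N/8}.
\end{equation}
By the choice of $k_0$, the set $G_q$ contains $T(q')$ for every $q'\in\Q_k(Q)$ which intersects $q$. In particular these sets cover $S_{2^{-k}}$, so $\|u\|_{S_{2^{-k}}}\leq C\omega$. Lemma \ref{lem:layer} yields
\[
H(0,1/16)\leq C\omega^\beta\leq Ce^{-11N}.
\]
On the other hand, $N(0,2^{-i})\leq2N$ for $0\leq i\leq4$, whence $H(0,1/16)\geq e^{-10N}$. Thus $N\leq\log C$, where $C$ depends only on $n$. We take $k_1=k$ and $N_1=\max\{1,\log C\}$.
\end{proof}

Let now $k\geq k_1$, and put
\[
M=2^{k(n-1)},\qquad\vartheta=1-\frac1{4M}.
\]
We call the $M$ cubes in $\Q_k(Q)$ the \emph{children} of $Q$. Choose $\ell=\ell(n,k)$ so small that Lemma \ref{lem:drop} holds and that Proposition \ref{prop:mono} holds with $(1+\epsilon)^k\leq1+\frac1{4M}$. Then, for admissible $Q$,
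\begin{equation}\label{eq:children}
\begin{split}
&N(q)\leq\big(1+\tfrac1{4M}\big)N(Q)\quad\text{for every child }q,\\
&N(q)\leq\tfrac12N(Q)\quad\text{for some child }q,\text{ if }N(Q)>N_1.
\end{split}
\end{equation}
Since $(M-1)(1+\frac1{4M})+\frac12\leq\vartheta M$, it follows that
\begin{equation}\label{eq:mean}
\sum_{q\in\Q_k(Q)}N(q)|q|\leq\vartheta N(Q)|Q|\qquad\text{if }N(Q)>N_1.
\end{equation}

The last auxiliary result is the blow-up step of \cite[Section 5.2]{GRSU20}, in a form which is uniform in the domain.

\begin{lem}[Bounded index]\label{lem:bounded}
For every $N_*>0$ there are $c,\ell>0$ with the following property. If $0\in\p D$ and $u$ is an $\ell$-solution in $B_2$ with $N(0,1)\leq N_*$, then
\[
\big|\{x'\in B'_{1/2}:|u(x',\gamma(x'))|\geq cH(0,2)\}\big|\geq c.
\]
\end{lem}

\begin{proof}
Otherwise there are counterexamples $u_j$ with $c=\ell=1/j$ and $H(0,2)=1$. The limit $u_0$ from Lemma \ref{lem:comp} satisfies $\|u_0\|_{B_1^+}\geq e^{-N_*}$. The traces of $\tilde u_j$ tend to zero in measure on $B'_{1/2}$, so $u_0=0$ there. Since $u_0$ is even, also $\p_nu_0=0$ there. A harmonic function with these Cauchy data is zero, which is a contradiction.
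\end{proof}

\subsection{Proof of Theorem \ref{thm:ucp}(i)}

Fix $k=k_1$. Let $\ell_0$ be so small that \eqref{eq:mean} holds and that Lemma \ref{lem:bounded} holds with $N_*=N_1$. Assume $u\not\equiv0$, so that $u$ vanishes on no nonempty open set. By Lemma \ref{lem:loc} and a countable covering, it suffices to show that
\[
Z=\{x'\in Q:u(x',\gamma(x'))=0\}
\]
is a null set whenever $u$ is an $\ell_0$-solution and $Q$ is admissible.

\medskip
\emph{Step 1: Doubling along a sequence of scales.}
Let $\mathcal B_j$ consist of those $q\in\Q_{jk}(Q)$ for which $q$ and all its ancestors up to $Q$ have index greater than $N_1$. Iterating \eqref{eq:mean} gives
\[
N_1\sum_{q\in\mathcal B_j}|q|\leq\sum_{q\in\mathcal B_j}N(q)|q|\leq\vartheta^jN(Q)|Q|\to0.
\]
Hence almost every point of $Q$ lies in a cube $q\in\bigcup_j\Q_{jk}(Q)$ with $N(q)\leq N_1$. The same argument applies to each descendant of $Q$. So for almost every $x'\in Q$ there are radii $r_j\to0$ with $N(x,r_j)\leq N_1$, where $x=(x',\gamma(x'))$.

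\medskip
\emph{Step 2: Density points.}
At each such point, Lemma \ref{lem:bounded} and rescaling give $|B'_{r_j/2}(x')\setminus Z|\geq cr_j^{n-1}$. Thus almost no point is a density point of $Z$, and $|Z|=0$.\qed

\subsection{Proof of Theorem \ref{thm:ucp}(ii)}

We use the following theorem of Jerison and Kenig \cite{JK81}. If $u\in H^1(O)$ is harmonic in a bounded Lipschitz domain $O$ and $\p_\nu u\in L^2(\p O)$, then its trace is in $H^1(\p O)$, and the $L^2$ norm of the tangential gradient is at most $C\|\p_\nu u\|_{\p O}$. Here $C$ depends on the Lipschitz character of $O$.

Let $u$ be a Neumann $\ell$-solution in $B_2$, with $0\in\p D$, and let $g(x')=u(x',\gamma(x'))$. By Lemma \ref{lem:cacc} and the coarea formula, there is $t\in(3/4,1)$ such that the Neumann data of $u$ on the boundary of $O=\{|x'|<t,\ 0<d<t\}$ have $L^2$ norm at most $C\|u\|_{D_2}$. Hence
\begin{equation}\label{eq:jk}
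\|\nabla g\|_{B'_{1/2}}\leq C\|u\|_{D_2}.
\end{equation}
The same argument shows that the tangential gradient in the theorem is well defined.

Assume now that $u$ is not constant. For each $c\in\C$ the function $u-c$ is again a Neumann solution, and we write $N_{u-c}$ for its doubling index. For admissible $Q$ put
\[
N^*(Q)=\sup_{c\in\C}N_{u-c}(Q).
\]
This is finite, because $1$ and $u$ are linearly independent on each $D_{r_Q}(x)$ and $\hat Q$ is compact. Proposition \ref{prop:mono} applies to every $u-c$. It remains to adapt Lemmas \ref{lem:drop} and \ref{lem:bounded}.

\medskip
\emph{Step 1: Lemma \ref{lem:drop} holds for $N^*$, with a larger $N_1$.}
We keep the notation of its proof, now with $N=N^*(Q)$. Normalize $u$ to have mean zero and norm one on $D_2$, so that $1\leq\|u-c\|_{D_2}\leq1+C|c|$ for all $c$. If $N^*(q)>N/4$ for all $q\in\Q_k(Q)$, the argument for \eqref{eq:omega} gives points $x_q$ and constants $c_q$ with
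\[
\|u-c_q\|_{G_q}\leq\omega(1+C|c_q|).
\]
Also $|c_q||G_q|^{1/2}\leq1+\|u-c_q\|_{G_q}$. If $N$ is large, so that $\omega$ is small, these inequalities imply $|c_q|\leq C$ and $\|u-c_q\|_{G_q}\leq C\omega$. If $q$ and $q'$ intersect, then $T(q)\subset G_q\cap G_{q'}$, and so $|c_q-c_{q'}|\leq C\omega$. The cubes meeting $B'_{1/2}$ form a connected family of bounded size. Hence there is one constant $c$ with
\[
\|u-c\|_{S_{2^{-k}}}\leq C\omega\|u-c\|_{D_2}.
\]
Since $N_{u-c}(0,1)\leq N$, the end of the proof of Lemma \ref{lem:drop} applies to $u-c$ and bounds $N$ in terms of $n$. In particular \eqref{eq:mean} holds for $N^*$.

\medskip
\emph{Step 2: Bounded index.}
We claim that there are $c_0,\ell>0$ such that, if $N_{u-c}(0,1)\leq N_1$ for all $c$, then $\nabla g\neq0$ on a subset of $B'_{1/2}$ of measure at least $c_0$. Otherwise take counterexamples $u_j$ with $c_0=\ell=1/j$. Normalize them to have mean zero on $D^j_1$ and norm one on $D^j_2$. The limit $u_0$ from Lemma \ref{lem:comp} has mean zero on $B_1^+$ and $\|u_0\|_{B_1^+}\geq e^{-N_1}$, so it is not constant. By \eqref{eq:jk} and H\"older's inequality, $\nabla g_j\to0$ in $L^1(B'_{1/2})$. Thus the even harmonic function $u_0$ is constant on $B'_{1/2}$, and hence constant, a contradiction.

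\medskip
After decreasing $\ell_0$, the two steps in the proof of part (i) can be repeated with $N^*$ and the set $\{\nabla g=0\}$. They show that this set has measure zero.\qed

\section{Nodal Sets of Neumann Eigenfunctions}\label{sec:nodal}

We need two classical interior estimates for harmonic functions. First, if $O$ is open and connected, $F\subset O$ is compact and $B\subset O$ is a ball, then a chain of three balls inequalities gives
\begin{equation}\label{eq:chain}
\|u\|_F\leq C\|u\|_B^\theta\|u\|_O^{1-\theta}
\end{equation}
for some $\theta\in(0,1)$. The constants are uniform over balls of a fixed radius whose centers lie in a compact subset of $O$. Second, if $u\not\equiv0$ is real and harmonic in $B_{4\rho}(y)$, then by \cite{DF88,Lin91}
\begin{equation}\label{eq:df}
\Hm^{n-1}(\{u=0\}\cap B_\rho(y))\leq C\rho^{n-1}\Big(1+\log\frac{\|u\|_{B_{4\rho}(y)}}{\|u\|_{B_\rho(y)}}\Big).
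\end{equation}

\begin{prop}[Local nodal bound]\label{prop:nodal}
There are $\ell,C>0$, depending only on $n$, such that for every real Neumann $\ell$-solution and every admissible cube $Q$,
\[
\Hm^{n-1}(\{u=0\}\cap T(Q))\leq C(N(Q)+1)|Q|.
\]
\end{prop}

\begin{proof}
\emph{Step 1: Cubes without zeros.}
Let $Q=[-\frac12,\frac12]^{n-1}$ and $0\in\p D$. After flattening the boundary and reflecting evenly, $u$ solves a uniformly elliptic equation in divergence form. The De Giorgi--Nash theorem \cite[Theorem 8.24]{GT} bounds a H\"older norm of $u$ on $\overline{D_1}$ by $CH(0,2)$. If $N(Q)\leq2N_1$ and $\ell$ is small, Lemma \ref{lem:bounded} gives $y\in\p D$ with $|y'|<1/2$ and $|u(y)|\geq cH(0,2)$. So there is $k\geq k_1$, depending only on $n$, such that $u$ has no zero in $\overline{T(q)}$ for the cube $q\in\Q_k(Q)$ containing $y'$. By scaling, every admissible cube of index at most $2N_1$ has such a child. We fix this $k$, and then decrease $\ell$ so that \eqref{eq:children} holds.

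\medskip
\emph{Step 2: Geometric decay.}
Set $\tilde N(Q)=0$ if $u$ has no zero in $\overline{T(Q)}$, and $\tilde N(Q)=\max\{N(Q),N_1\}$ otherwise. Every child satisfies $\tilde N(q)\leq(1+\frac1{4M})\tilde N(Q)$. At least one child satisfies $\tilde N(q)\leq\tilde N(Q)/2$, by \eqref{eq:children} if $N(Q)>2N_1$ and by Step 1 otherwise. As in \eqref{eq:mean}, we obtain
\begin{equation}\label{eq:decay}
\sum_{q\in\Q_{jk}(Q)}\tilde N(q)|q|\leq\vartheta^j\tilde N(Q)|Q|,\qquad j\geq0.
\end{equation}

\medskip
\emph{Step 3: The interior pieces.}
The set $T(Q)$ is the union of the sets $W(q)=T(q)\cap\{d\geq2^{-k}r_q\}$ over all $q\in\Q_{jk}(Q)$, $j\geq0$. Fix such a cube $q$ and a point $y\in W(q)$. Put $r=r_q$, $\rho=2^{-k}r/16$ and $x=(y',\gamma(y'))\in\hat q$. The cone
\[
O=\{z\in B_{2r}(x):z_n-x_n>|z'-x'|/10\}
\]
lies in $D$. It contains the closures of $B_{4\rho}(y)$ and of the ball in \eqref{eq:inside}. From \eqref{eq:inside} and the rescaled form of \eqref{eq:chain}, we get
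\[
\|u\|_{B_\rho(y)}\geq e^{-C(N(q)+1)}H(x,2r).
\]
Now cover $W(q)$ by a bounded number of such balls and apply \eqref{eq:df}. This gives
\[
\Hm^{n-1}(\{u=0\}\cap W(q))\leq C\tilde N(q)|q|,
\]
which is also true when $\tilde N(q)=0$. Summation with \eqref{eq:decay} finishes the proof.
\end{proof}

\begin{rmk}
By \eqref{eq:decay}, at most $\tilde N(Q)(\vartheta M)^j$ cubes $q\in\Q_{jk}(Q)$ have a zero of $u$ in $\hat q$. So, for Neumann solutions, the zero set in $\hat Q$ has Hausdorff dimension at most $(n-1)\log(\vartheta M)/\log M$, which is less than $n-1$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:nodal}]
Let $\|u\|_\Omega=1$. The function $v(x,t)=u(x)e^{\sqrt\lambda t}$ is harmonic in $\Omega\times\R$ and satisfies the Neumann condition. The boundary of $\Omega\times\R$ is $\ell_0$-Lipschitz, and we take $\ell_0$ so small that \eqref{eq:inside} and Proposition \ref{prop:nodal} hold in dimension $n+1$. All coverings below are independent of $\lambda$, and all balls are chosen so small that they stay in $\R^n\times(-2,3)$. Since $\lambda$ is at least the first positive Neumann eigenvalue, additive constants can be absorbed in $C\sqrt\lambda$.

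With $O=\Omega\times(-2,3)$ we have $\|v\|_O\leq e^{C\sqrt\lambda}$ and $\|v\|_{\Omega\times(0,1)}\geq1$. Cover $\p\Omega\times[0,1]$ by finitely many balls in which \eqref{eq:inside} applies. The rest of $\Omega\times[0,1]$ is a compact subset of $O$. Hence there is a fixed compact set $F\subset O$ with $\|v\|_F\geq e^{-C\sqrt\lambda}$. By \eqref{eq:chain},
\begin{equation}\label{eq:lower}
\|v\|_B\geq e^{-C\sqrt\lambda}
\end{equation}
uniformly over balls $B\subset O$ of a fixed radius with centers in a fixed compact subset of $O$.

Next choose finitely many admissible cubes $Q$, in local coordinates, such that the sets $T(Q)$ cover $\Omega\times[0,1]$ up to a compact subset of $O$. For $x\in\hat Q$, the set $D_{r_Q}(x)$ contains the ball of radius $r_Q/4$ centered at height $r_Q/2$ above $x$. So \eqref{eq:lower} gives $N(Q)\leq C\sqrt\lambda$. We apply Proposition \ref{prop:nodal} in the sets $T(Q)$, and \eqref{eq:df} with \eqref{eq:lower} in the remaining compact set. The result is
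\[
\Hm^n(\{u=0\}\times[0,1])\leq C\sqrt\lambda.
\]
The zero set of the real analytic function $u$ is countably $(n-1)$-rectifiable, so the left side equals $\Hm^{n-1}(\{u=0\})$.
\end{proof}

\appendix

\section{Carleman Estimate}\label{sec:carl}

The following estimate is classical. We include the proof because the radial derivative term, with the full power of $\tau$, is needed in Section \ref{sec:three}.

\begin{prop}\label{prop:carl}
Let $\rho=|x-x_0|$ and $\mathcal A=\{R_1<\rho<R_2\}$, where $0<R_1<R_2<\infty$. Let $\mu\in(0,1)$ satisfy $\mu|\log\rho|\leq1/2$ on $\mathcal A$, and put $\phi=-\log\rho+\frac\mu2(\log\rho)^2$. There are $C,\tau_0$, depending only on $n,R_1,R_2,\mu$, such that
\[
\tau^{3/2}\|e^{\tau\phi}U\|_{\mathcal A}+\tau\|\p_\rho(e^{\tau\phi}U)\|_{\mathcal A}\leq C\|e^{\tau\phi}(\Delta-V)U\|_{\mathcal A}
\]
whenever $\tau\geq\tau_0$, $|V|\leq1$, and $U\in H^2(\R^n)$ has compact support in $\mathcal A$.
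\end{prop}

\begin{proof}
The term $VU$ can be absorbed for large $\tau$, so by density we may assume that $V=0$ and $U\in C_c^\infty(\mathcal A)$. Let $t=\log\rho$, $f(t)=-t+\mu t^2/2$ and $W=\rho^{(n-2)/2}e^{\tau\phi}U$, viewed as a function on $\R\times S^{n-1}$. Then $\rho^{(n+2)/2}e^{\tau\phi}\Delta U=(S+A)W$, where
\[
S=\p_t^2+\tau^2(f')^2+\Delta_{S^{n-1}}-\frac{(n-2)^2}4,\qquad A=-2\tau f'\p_t-\tau\mu.
\]
The operator $S$ is symmetric, $A$ is antisymmetric, and $[S,A]=-4\tau\mu\p_t^2+4\tau^3\mu(f')^2$. Since $|f'|\geq1/2$ on the support of $W$, we have in $L^2(\R\times S^{n-1})$
\[
\|(S+A)W\|^2=\|SW\|^2+\|AW\|^2+([S,A]W,W)\geq\|AW\|^2+\mu\tau^3\|W\|^2.
\]
Moreover $\tau\|\p_tW\|\leq\|AW\|+\tau\mu\|W\|$. Hence $\tau^{3/2}\|W\|+\tau\|\p_tW\|\leq C\|(S+A)W\|$. Finally,
\[
\p_tW=\rho^{n/2}\p_\rho(e^{\tau\phi}U)+\frac{n-2}2W,
\]
and $\rho$ is bounded above and below on $\mathcal A$. Returning to Cartesian coordinates gives the claim.
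\end{proof}

\end{document}
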